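\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\newtheorem{ex}{Example}
\def\e{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\po{P_{\omega}}
\def\VV{\mathsf{V}}
\def\HH{\mathsf{H}}

\title[The critical contact process with arbitrary disorder]
{The critical contact process on $\Z$ dies out at every strength of disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Contact process, random environment, critical point, activated scaling, Sinai's walk, persistence.}

\begin{document}

\begin{abstract}
We consider the contact process on $\Z$ with independent random recovery and infection rates, bounded away from zero and infinity. We prove that it dies out at its critical point, with no assumption on the strength of the disorder. More precisely, it survives if and only if its extinction time on a segment grows exponentially, and this is an open condition on the law of the rates. We also show that the critical tunnelling exponent can only be $0$ or $1/2$, and that the value $1/2$ determines the decay of the survival probability. The proofs construct an effective potential, and adapt the good and bad environments introduced by Devulder for the persistence of Sinai's walk.
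\end{abstract}

\maketitle

\section{Introduction}

We study the contact process on $\Z$ with random rates. Fix $\e_0\in(0,1)$. An {\it environment} is a family $\omega=(\lambda_x,\mu_x)_{x\in\Z}$ of numbers in $[\e_0,1]$; the upper bound only fixes the unit of time. Given $\omega$, the set $\xi_t\subset\Z$ of infected sites evolves as follows. An infected site $x$ recovers at rate $\mu_x$, and the infection passes along the edge $\{x,x+1\}$, in either direction, at rate $\lambda_x$. We write $\xi^A$ for the process started from $A$, and $\xi^x$ if $A=\{x\}$.

Let $\M$ be the set of laws $\eta$ of the environment under which
\begin{equation}\label{iid}
(\lambda_x)_{x\in\Z}\text{ and }(\mu_x)_{x\in\Z}\text{ are two independent i.i.d. sequences,}
\end{equation}
with the topology of weak convergence. The {\it quenched law} of the process is $\po$, and its {\it annealed law} is $\P=\int\po\,\eta(\mathrm d\omega)$. The process {\it survives} if
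$$\rho(\eta):=\P(\xi^0_t\neq\emptyset\ \ \forall t\geq0)$$
is positive, and {\it dies out} otherwise. A law is {\it critical} if it lies on the boundary of $\{\rho>0\}$.

For constant rates, Bezuidenhout and Grimmett \cite{BG} proved that the critical process dies out; see also Duminil-Copin, Tassion and Teixeira \cite{DTT} for quantitative results in dimension one. Steif and Warfheimer \cite{SW} extended the theorem to an environment which evolves in time. For static environments, sufficient conditions for survival or extinction were given by Bramson, Durrett and Schonmann \cite{BDS}, Liggett \cite{Lig92}, Klein \cite{Klein}, and Newman and Volchan \cite{NV}. These conditions do not reach the critical point. The block construction of \cite{BG} does not apply either, because one unfavourable stretch of the environment spoils a whole column of blocks. Indeed that construction yields linear growth, whereas by \cite{BDS} the disordered process can survive without growing linearly. As far as we know, the literature has no analogue of the theorem of \cite{BG} for general static disorder on $\Z$.

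We provide one. Let $\tau_n$ be the extinction time of the process restricted to $\{0,\dots,n-1\}$, with all sites initially infected.

\begin{theo}\label{ThMain}
There is a continuous function $m:\M\to\R$ such that, for every $\eta\in\M$,
\begin{enumerate}
\item[(i)] $n^{-1}\log\tau_n\to\max(m(\eta),0)$ in $\P$-probability;
\item[(ii)] the process survives if and only if $m(\eta)>0$.
\end{enumerate}
In particular $\{\rho>0\}$ is open, and the process dies out for every critical law.
\end{theo}

The nature of the critical point has been debated in physics. Hooyberghs, Igl\'oi and Vanderzande \cite{HIV} predicted that strong disorder leads to the infinite randomness fixed point of Fisher \cite{Fisher}, where scaling is {\it activated}: $\log\tau_n\approx n^\psi$, with tunnelling exponent $\psi=1/2$. For weaker disorder they found exponents depending on $\eta$. The simulations of Vojta and Dickison \cite{VD} support Fisher's exponents at all strengths of disorder, while those of Fallert and Taraskin \cite{FT} show activated scaling with exponents depending on $\eta$. Our second result excludes this last possibility. Let $W$ be a standard Brownian motion.

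\begin{theo}\label{ThDich}
For every critical law $\eta\in\M$, one of the following holds.
\begin{enumerate}
\item[(a)] For every $\e>0$, $n^{-\e}\log\tau_n\to0$ in $\P$-probability.
\item[(b)] For some $\sigma>0$, $n^{-1/2}\log\tau_n$ converges in law under $\P$ to $\sigma\sup_{[0,1]}|W|$, and
$$\P(\xi^0_t\neq\emptyset)=(\log t)^{-\frac{3-\sqrt5}{2}+o(1)},\qquad t\to+\infty.$$
\end{enumerate}
\end{theo}

Constant rates belong to case (a). We do not determine here which case holds for a given nonconstant law, and Theorem \ref{ThMain} does not require it. Here are two applications of Theorem \ref{ThMain}, after a linear change of time.

\begin{ex}
Multiply all infection rates by a parameter $\lambda$. By comparison with constant rates, there is a critical value $\lambda_c\in(0,\infty)$. The process dies out at $\lambda_c$, and $\tau_n$ grows exponentially for every $\lambda>\lambda_c$. Moreover $\rho\to0$ as $\lambda\downarrow\lambda_c$, since $\rho$ is the infimum over $n$ of the probabilities of reaching distance $n$, which are continuous in $\lambda$.
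\end{ex}

\begin{ex}
In the model of \cite{BDS}, the infection rate is $1$, and the recovery rate is $\mu'$ with probability $p$ and $\mu''$ otherwise. The parameters $(p,\mu',\mu'')$ for which the process survives form an open subset of $[0,1]\times(0,\infty)^2$.
\end{ex}

Our starting point is the work of Devulder \cite{Dev} on the persistence of additive functionals of Sinai's walk. There, the outcome is decided by two patterns of the potential. In a {\it bad environment}, the slope containing the origin is at some scale enclosed between two markedly higher slopes of the opposite direction. This is called a {\it strong change of sign}. In a {\it good environment}, the origin lies in nested slopes of the same direction, with a margin which allows an induction on the scale. We use the first pattern as a trap for the infection, and the second one to make it survive.

That the contact process should be described by such slopes is the heuristic content of the renormalization of \cite{HIV}; see also \cite{IM}. However, this process has no explicit potential. We therefore express the two patterns in terms of lifetimes and crossing times, and construct from these an approximate potential, valid in every environment. Its drift is $m(\eta)$.

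Section \ref{SectPrel} contains the basic inequalities and the potential. We prove survival for $m>0$ in Section \ref{SectGood} and extinction for $m\leq0$ in Section \ref{SectBad}. Theorem \ref{ThDich} is proved in Section \ref{SectDich}. Two technical proofs are postponed to Section \ref{SectTech}.

The letters $c,C$ denote positive constants which may change from line to line. In Subsection \ref{SubLife}, Proposition \ref{PropPot} and Section \ref{SectTech} they depend only on $\e_0$. The norm of $L^q(\eta)$, $q\geq2$, is $\|\cdot\|_q$, and $\delta:=\frac{3-\sqrt5}2$.

\section{Preliminaries}\label{SectPrel}

\subsection{Graphical construction}
Each site $x$ carries a Poisson process of recovery marks of rate $\mu_x$. Each edge $\{x,x+1\}$ carries two Poisson processes of arrows of rate $\lambda_x$, one for each direction. A {\it path} moves forward in time, may follow arrows, and avoids recovery marks. We write $A\to B$ if a path joins $A$ to $B$, so that $\xi^A_t=\{y:A\times\{0\}\to(y,t)\}$. We use three standard properties of $\po$ (see \cite{Lig99}).
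\begin{itemize}
\item {\it Harris' inequality.} Two increasing events, or two decreasing ones, are positively correlated. Here increasing means preserved by adding arrows and removing recovery marks.
\item {\it Reversal.} The law is invariant under reversing time and all the arrows.
\item {\it Planarity.} Two paths which exchange their order must meet.
\end{itemize}
For a site $x$, let $\rho_x(T):=\po(\xi^x_T\neq\emptyset)$ and $\rho_x:=\inf_T\rho_x(T)$.

\begin{lemma}\label{LemReturn}
For $0\leq s\leq T$, we have $\po[(x,0)\to(x,s)]\geq\rho_x(T)^2/4$.
\end{lemma}

\begin{proof}
Up to exchanging left and right, $(x,0)\to[x,\infty)\times\{s\}$ has probability at least $\rho_x(T)/2$. By reversal, so has $[x,\infty)\times\{0\}\to(x,s)$. Two such paths meet, and Harris' inequality concludes the proof.
\end{proof}

\subsection{Lifetimes and crossing times}\label{SubLife}
A {\it cell} is a site or an edge, the edge $\{x,x+1\}$ being placed at $x+\frac12$. An {\it interval} is a finite, possibly empty, set $I$ of consecutive cells, and $\#I$ is its cardinality. A bounded real interval stands for the set of cells it contains. Once a cell of $I$ is specified, $I^-$ and $I^+$ denote the parts of $I$ strictly to its left and to its right.

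Let $\VV(I,T)$ be the event that some path stays in $I$ throughout $[0,T]$. Let $\HH(I,T)$ be the event that $I$ is {\it crossed} during $[0,T]$, that is, some path goes from the left end of the first edge of $I$ to the right end of its last edge. This event is certain if $I$ has no edge. By reversal, crossing from right to left has the same probability. Both events depend only on the Poisson processes of the cells of $I$. We set
$$\alpha(I):=\inf\{t\geq0:\po[\VV(I,e^t)]\leq\tfrac12\},\qquad
\beta(I):=\inf\{t\geq0:\po[\HH(I,e^t)]\geq\tfrac12\}.$$
These are nondecreasing in $I$ and continuous in the rates. As the rates are at most $1$, both tend to infinity with $\#I$, uniformly in $\omega$. For integers $k\geq1$ and real $T\geq1$,
\begin{align}
\po[\VV(I,ke^{\alpha(I)})]&\leq2^{-k},&\po[\HH(I,ke^{\beta(I)})^c]&\leq2^{-k},\label{eqLate}\\
\po[\VV(I,T)^c]&\leq2Te^{-\alpha(I)},&\po[\HH(I,T)]&\leq2Te^{-\beta(I)}.\label{eqEarly}
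\end{align}
Both lines follow from the independence of disjoint time windows. For \eqref{eqEarly}, an event of probability $p$ occurs in one of $\lceil1/p\rceil\leq2/p$ windows with probability at least $1/2$.

The next two lemmas describe cells at which an interval can be cut.

\begin{lemma}\label{LemSite}
For every site $x\in I$ and every $t\geq0$,
$$(\beta(I)-t)_+\leq(\beta(I^-)-t)_++(\beta(I^+)-t)_++C-2\log\rho_x(e^t).$$
\end{lemma}

\begin{proof}
We may assume that $I^\pm$ are nonempty. Let $y<x<z$ be the sites joined by a crossing of $I$. Put $B:=e^t$, $T_1:=B\vee e^{\beta(I^-)}$ and $T_2:=B\vee e^{\beta(I^+)}$. Since the direction of crossing is irrelevant, we may assume $T_2\leq T_1$.

A crossing of $I^+$ during $[0,T_2]$ starts in one of $\lceil T_2/B\rceil$ windows of length $B$. Hence $\{x\}\times[0,B]\to\{z\}\times[0,T_2]$ has probability at least $B/(4T_2)$. The latest starting time in $[0,B]$ of such a path is a stopping time in reversed time. Lemma \ref{LemReturn} thus gives
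$$\po\big[(x,0)\to\{z\}\times[0,T_2]\big]\geq\rho_x(B)^2B/(16T_2).$$
By the strong Markov property at the time when the first crossing from $y$ to $x$ is completed, $\po[\HH(I,2T_1)]$ is at least half of this bound. We conclude with \eqref{eqEarly}.
\end{proof}

\begin{lemma}\label{LemEdge}
Consider an edge of $I$ and $t\geq0$. Assume that for every $s\in[e^t,2e^t]$, with probability at least $1/8$ no path in $I$ joins $I^-\times\{0\}$ to $I^+\times\{s\}$. Then
$$(\alpha(I)-t)_+\leq(\alpha(I^-)-t)_++(\alpha(I^+)-t)_++C.$$
\end{lemma}

This lemma is proved in Section \ref{SectTech}. For $t=0$ its hypothesis always holds, as $e^{-2}>1/8$. Also $\rho_x(1)\geq e^{-1}$. Therefore, if $I$ is split into two adjacent intervals $I_1,I_2$ and $f\in\{\alpha,\beta\}$,
\begin{equation}\label{eqSub}
f(I)\leq f(I_1)+f(I_2)+C,\qquad\text{and so}\qquad f(I)\leq C\,\#I.
\end{equation}
In the other direction, we have the following form of the decimation rules of \cite{HIV}.

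\begin{lemma}\label{LemMerge}
Let $\{f,g\}=\{\alpha,\beta\}$, and let $I_1,I_2$ be disjoint subintervals of $I$. If $g(I)\leq t$ and $f(I_1)+f(I_2)\geq2t+x$ with $x\geq0$, then
$$f(I)\geq t+x-C\log(2+x).$$
\end{lemma}

\begin{proof}
Let $L:=\lceil2x\rceil+1$, and divide time into windows of length $T:=Le^t$.

Take first $f=\alpha$. Suppose that, for each $j\leq k$, one of $I_1,I_2$ contains a path $\gamma_j$ lasting through windows $j$ and $j+1$, and that $I$ is crossed in both directions during window $j+1$. In this window, either $\gamma_j$ meets $\gamma_{j+1}$, or one of the two crossings leads from $\gamma_j$ to $\gamma_{j+1}$. So $\VV(I,kT)$ occurs. By \eqref{eqLate}, \eqref{eqEarly} and independence,
$$\po[\VV(I,kT)^c]\leq k\big(16T^2e^{-f(I_1)-f(I_2)}+2^{1-L}\big)\leq18kL^2e^{-x}.$$

Now take $f=\beta$. A minimal crossing of $I$ either stays in $I$ during a full window, or crosses both $I_1$ and $I_2$ within two consecutive windows. Hence $\po[\HH(I,kT)]$ satisfies the same bound.

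In both cases, $e^{f(I)}\geq kT$ for $k=\lfloor e^x/(40L^2)\rfloor$. This proves the lemma for large $x$. For bounded $x$ it follows from $f(I)\geq f(I_1)\vee f(I_2)\geq t$.
\end{proof}

\subsection{Potential}
For $f\in\{\alpha,\beta\}$ and $t\geq0$, let
$$f_t(I):=\max\sum_j\big(f(I_j)-t\big),\qquad F_t(I):=\alpha_t(I)-\beta_t(I),$$
where the maximum is over all families, possibly empty, of disjoint subintervals of $I$. If $\alpha(I)$ and $\beta(I)$ were the largest rise and the largest drop of a function on $I$, then $\alpha_t$ and $\beta_t$ would be its upward and downward truncated variations. Their difference would be within $t$ of the increment of the function (see {\L}ochowski \cite{Loch}). We use this formula as a definition.

When $I$ is split into adjacent intervals $I_1,I_2$, at most one member of a family meets both. By \eqref{eqSub}, $0\leq f_t(I)-f_t(I_1)-f_t(I_2)\leq t+C$, and so
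\begin{equation}\label{eqAdd}
|F_t(I)-F_t(I_1)-F_t(I_2)|\leq t+C.
\end{equation}
The following deterministic statement, proved in Section \ref{SectTech}, says that $\alpha$ and $\beta$ are indeed close to the largest rise and drop of this potential.

\begin{prop}\label{PropPot}
Let $n\geq2$, $\#I\leq n$, $h\geq0$ and $M\geq1$. Assume that $I$ does not contain more than $M$ disjoint intervals on which $\alpha\vee\beta>h$. Then, with $E:=CM^4\log n$,
\begin{gather}
|F_t(I)-F_h(I)|\leq t-h+E,\qquad t\geq h,\label{eqLevel}\\
\Big|(\alpha(I)-h)_+-\max_{J\subset I}F_h(J)\Big|\leq E,\qquad
\Big|(\beta(I)-h)_++\min_{J\subset I}F_h(J)\Big|\leq E.\label{eqRise}
\end{gather}
\end{prop}

We now let the environment be random. A {\it block} is an interval $I=[a,b)$ with integers $a\leq b$, and $|I|:=b-a$. For $\gamma\in(0,1]$, consider the property
\begin{equation}\tag{$H_\gamma$}
\forall q\geq2,\ \exists C_q,\ \forall n\geq1,\qquad\|\alpha[0,n)\vee\beta[0,n)\|_q\leq C_qn^\gamma.
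\end{equation}
By \eqref{eqSub}, $(H_1)$ holds uniformly on $\M$. By the {\it union bound} we mean the following remark. If at most $Cn^3$ variables have $L^q$ norms at most $C_qA$ for every $q$, then their maximum has $L^q$ norm at most $C_{q,\e}n^\e A$ for every $q$ and every $\e>0$.

\begin{lemma}\label{LemX}
Assume $(H_\gamma)$, and that $\theta:=\gamma-\gamma^2/10$ is not $1/2$. For a block $I$, set $X(I):=F_{|I|^\theta}(I)$ and $\overline X(I):=X(I)-\E X(I)$. If $I$ is split into two blocks $I_1,I_2$, and $J$ ranges over the sub-blocks of $I$, then
\begin{gather}
\|X(I)-X(I_1)-X(I_2)\|_q\leq C_q|I|^\theta,\label{eqXadd}\\
\|\alpha(I)-\max\nolimits_JX(J)\|_q+\|\beta(I)+\min\nolimits_JX(J)\|_q\leq C_q|I|^\theta.\label{eqXrise}
\end{gather}
If $I$ is split into $k$ blocks $I_i$ of length $\ell$, then
\begin{equation}\label{eqXblocks}
\Big\|\overline X(I)-\sum_i\overline X(I_i)\Big\|_q\leq C_q\ell^\theta k^{\theta\vee\frac12}.
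\end{equation}
Finally, there is a number $m=m(\eta)$, independent of $\gamma$ and continuous in $\eta$, such that
\begin{equation}\label{eqXmean}
\big|\E X(I)-m|I|\big|\leq C|I|^\theta,\qquad\big\|X(I)-m|I|\big\|_q\leq C_q|I|^{\theta\vee\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n:=|I|$. Let $E(I)$ be the error in Proposition \ref{PropPot} for $h=n^\theta$ and the smallest possible $M$. Always $M\leq2n$. Put $r:=\lceil n^{1-\gamma/8}\rceil$, so that $r^\gamma\leq2n^{\theta-\gamma^2/40}$. By $(H_\gamma)$, outside an event whose probability decays faster than any power of $n$, all sub-blocks of length $r$ satisfy $\alpha\vee\beta\leq n^\theta$. In that case $M\leq2n/r\leq2n^{\gamma/8}$. Thus $\|E(I)\|_q\leq C_qn^{0.6\gamma}$. Since $\theta\geq0.9\gamma$, the union bound gives $\|\max_JE(J)\|_q\leq C_qn^\theta$. By \eqref{eqLevel},
$$\big\|\max\nolimits_J|F_{n^\theta}(J)-X(J)|\big\|_q\leq C_qn^\theta.$$
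Now \eqref{eqXadd} follows from \eqref{eqAdd}. A subinterval of $I$ differs from a sub-block by at most two cells, so \eqref{eqXrise} follows from \eqref{eqRise} and \eqref{eqAdd}.

Split the $k$ blocks into two nearly equal groups, and iterate. Then $X(I)-\sum_iX(I_i)$ is a sum of defects as in \eqref{eqXadd}. Those of generation $j\leq\log_2k$ are independent, there are at most $2^j$ of them, and their norms are at most $C_q(k\ell2^{-j})^\theta$. By the Marcinkiewicz--Zygmund inequality, their centered sum has norm at most $C_q2^{j/2}(k\ell2^{-j})^\theta$. Summing over $j$ gives \eqref{eqXblocks}.

For $m_n:=\E X[0,n)/n$, the same decomposition gives $|m_{k\ell}-m_\ell|\leq C\ell^{\theta-1}$. Exchanging $k$ and $\ell$, we see that $(m_n)$ is Cauchy, and its limit $m$ satisfies the first part of \eqref{eqXmean}. The second part then follows from \eqref{eqXblocks} with $\ell=1$. By \eqref{eqLevel}, $m$ is the same as for $\gamma=1$. For this value the constants are uniform on $\M$, so $m$ is a uniform limit of the continuous functions $\eta\mapsto m_n$.
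\end{proof}

For $\gamma=1$ we have $\theta=0.9$. So \eqref{eqXrise}, \eqref{eqXmean} and the union bound give, for every $\eta\in\M$,
\begin{equation}\label{eqLLN}
\|\alpha[0,n)-n\max(m,0)\|_q+\|\beta[0,n)-n\max(-m,0)\|_q\leq C_qn^{0.91}.
\end{equation}
By \eqref{eqLate} and \eqref{eqEarly}, and since $\alpha[0,n)\to\infty$,
\begin{equation}\label{eqTight}
\big(\log\tau_n-\alpha[0,n)\big)_{n\geq1}\text{ is tight under }\P.
\end{equation}
This proves Theorem \ref{ThMain}(i).

\subsection{$x$-extrema}
This subsection is needed only for Theorem \ref{ThDich}. Let $W$ be a two-sided Brownian motion. For a real interval $J$, let $W^\uparrow(J)$ be the supremum of $W(s')-W(s)$ over $s\leq s'$ in $J$, and let $W^\downarrow:=(-W)^\uparrow$.

Following Neveu and Pitman \cite{NP}, an {\it $x$-minimum} is a point which minimizes $W$ on an interval at both ends of which $W$ is higher by at least $x$. An {\it $x$-maximum} is an $x$-minimum of $-W$. These points alternate, and we label them $\dots<x_{-1}<x_0\leq0<x_1<x_2<\dots$. The pieces of $W$ between them are the {\it $x$-slopes}, and their heights are at least $x$. On an ascending $x$-slope, $W^\downarrow\leq x$.

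The direction of the {\it central slope} $[x_0,x_1]$ switches just after each level $x$ at which its height equals $x$. Such a level is a {\it change of sign}. As in \cite[Definition 3.2]{Dev}, it is {\it $a$-strong} if both neighbouring slopes have height at least $(1+a)x$.

\begin{fact}\label{FactSign}
\begin{enumerate}
\item[(i)] The probability that the central slope is ascending at all levels of $[1,y]$ is equivalent to $c\,y^{-\delta}$ as $y\to\infty$.
\item[(ii)] For every $\e>0$ there is $a>0$ such that, for large $y$, with probability at least $1-y^{-\delta+\e}$ there is an $a$-strong change of sign in $[1,y]$ with ascending central slope.
\end{enumerate}
\end{fact}

The exponent $\delta$ was found by Le Doussal, Monthus and Fisher \cite{LMF}, and (i) is due to Cheliotis \cite[Corollary 1]{Chel}. Part (ii) is the argument of \cite[Lemma 3.4]{Dev}, which we recall. By \cite[Corollary 5]{Chel}, the number of changes of sign in $[1,y]$, divided by $\log y$, satisfies a large deviation principle with speed $\log y$, whose rate function tends to $\delta$ at $0$. So for $\kappa>0$ small and $k=\lfloor\kappa\log y\rfloor$, there are at least $2k$ changes, except with probability $\frac12y^{-\delta+\e}$. By \cite[Lemma 3.3]{Dev} applied to $-W$, none of the first $2k$ is of the required kind with probability at most $(1-e^{-2a})^{k-1}$. This is less than $1/y$ if $a$ is small.

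\section{Proof of survival for $m>0$}\label{SectGood}

\subsection{Contact process in a good environment}
An environment is good if it contains nested intervals, each of which sustains the infection for much longer than is needed to cross the next one. As in \cite[Section 4]{Dev}, we then proceed by induction on the scale.

\begin{lemma}\label{LemGood}
Let $k\geq1$, $J_0\subset\dots\subset J_k$ and $r_i:=\alpha(J_i)-\beta(J_{i+1})$. Assume that $\sum_{i<k}(i+1)^2e^{-r_i}\leq1/80$. Then the process started from the sites of $J_0$ is alive at time $e^{\alpha(J_k)}$ with quenched probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $t_0:=0$ and $t_{i+1}:=t_i+(i+5)e^{\beta(J_{i+1})}$. Then $t_{i+1}\leq5(i+1)^2e^{\alpha(J_i)-r_i}$. We require, for every $i<k$, that $\VV(J_i,t_{i+1})$ occurs and that $J_{i+1}$ is crossed in both directions during $[t_i,t_{i+1}]$. By \eqref{eqLate} and \eqref{eqEarly}, this fails with probability at most
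$$\sum_{i<k}\big(10(i+1)^2e^{-r_i}+2^{-i-4}\big)\leq1/4.$$
On this event, every path staying in $J_i$ during $[0,t_i]$ is infected at time $t_i$. Indeed this holds for $i=0$. If it holds for $i$, a path realizing $\VV(J_i,t_{i+1})$ is infected during $[t_i,t_{i+1}]$. It infects any path staying in $J_{i+1}$ during this window, directly or through one of the two crossings.

Finally $e^{\alpha(J_k)}\geq t_k$, and $\VV(J_k,e^{\alpha(J_k)})$ has probability $1/2$.
\end{proof}

\subsection{Probability of good environments}
Assume $m>0$, and let $J_i:=[-2^in,2^in)$. By \eqref{eqLLN} and Markov's inequality, if $n$ is large, then with positive $\eta$-probability $r_i\geq m2^in$ for all $i\geq0$. Lemma \ref{LemGood} then applies for every $k$, and $\alpha(J_k)\to\infty$. So the process started from $J_0$ survives with positive probability. By additivity and translation invariance, $\rho(\eta)>0$.\hfill$\Box$

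\section{Proof of extinction for $m\leq0$}\label{SectBad}

\subsection{Sketch of the proof}
We assume that the process survives, and show that $m>0$. A bad environment is the analogue of a strong change of sign: the origin lies between two barriers which are, up to a constant factor, as slow to cross as the region around it is to die. Such an environment kills a large initial set with probability bounded below (Lemma \ref{LemBad}). Under survival, it must therefore be rare.

The conditions defining a bad environment are positively correlated, and under survival one can glue crossings at a bounded cost. It follows that the typical lifetime at one scale exceeds the typical crossing time at a much larger scale (Lemma \ref{LemRare}). Lemma \ref{LemMerge} then forces $\alpha[0,n)$ to grow almost linearly, and by \eqref{eqLLN} this requires $m>0$. In this argument it matters that the errors do not grow with $n$.

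\subsection{Contact process in a bad environment}
For integers $0<r<n$ and real $t,K>0$, define
$$\mathcal B(r,n,t,K):=\big\{\beta[-n,-r]\geq t,\quad\beta[r,n]\geq t,\quad\alpha[-n,n]\leq t+K\big\}.$$
Let $Q:=\{-r,\dots,r\}$. The device of restarting from a fully infected seed, used in the next proof, comes from \cite{BG}.

\begin{lemma}\label{LemBad}
For every $K$ there is $\e(K)>0$ such that, for all $r<n$, all $t\geq t_0(K,r)$ and all $\omega\in\mathcal B(r,n,t,K)$, the process $\xi^Q$ dies out with quenched probability at least $\e(K)$.
\end{lemma}

\begin{proof}
Suppose that this probability is less than $\e$. Let $T:=e^t$, and let $\zeta$ be the process started from $Q$ and restricted to $[-n,n]$. If $\zeta_T=\emptyset$, and neither $[r,n]$ nor $[-n,-r]$ is crossed outwards during $[0,T]$, then $\xi^Q_T=\emptyset$. By Harris' inequality, $\po(\zeta_T=\emptyset)\leq4\e$.

Let $s\leq T$. By Harris' inequality again, one of the events $\{\zeta_s\cap[0,n]=\emptyset\}$ and $\{\zeta_s\cap[-n,0]=\emptyset\}$, say the first, has probability at most $2\sqrt\e$. By reversal, with probability at least $1-4\sqrt\e$ there are paths in $[-n,n]$ from $Q\times\{0\}$ to $[0,n]\times\{s\}$ and from $[0,n]\times\{0\}$ to $Q\times\{s\}$. Either one of them goes from $Q$ to $Q$, or they meet. Hence
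$$\po(\zeta_s\cap Q=\emptyset)\leq4\sqrt\e,\qquad s\leq T.$$

By Markov's inequality, with probability at least $1-8\sqrt\e$, $\zeta_s$ meets $Q$ for at least half of the integers $s\in[T/2,T]$. At each such time, the conditional probability that $\zeta_{s+1}\supset Q$ is bounded below by a positive constant depending only on $r$ and $\e_0$. So if $t$ is large, with probability at least $1-9\sqrt\e$, $\zeta$ contains $Q$ at some time later than $T/2$.

We restart from $Q$ at that time, and repeat this $k:=\lceil2e^K\rceil$ times. This gives $\po[\VV([-n,n],e^{t+K})]\geq1-9k\sqrt\e$. For $\e=(20k)^{-2}$, this contradicts $\alpha[-n,n]\leq t+K$.
\end{proof}

\subsection{Probability of bad environments}

\begin{lemma}\label{LemRare}
Assume $\rho(\eta)>0$, and fix an integer $k\geq1$ and $K>0$. For $n$ large enough and every $t\in\R$,
$$\eta\big(\beta[0,kn]\geq t\big)\geq1/4\quad\Longrightarrow\quad\eta\big(\alpha[-n,n]\leq t+K\big)<1/2.$$
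\end{lemma}

\begin{proof}
The event $\{\rho_0>0\}$ is shift invariant, so $\rho_x>0$ for all $x$, $\eta$-a.s. Likewise, the graphical construction is ergodic under $\P$ for spatial shifts, so almost surely some $\xi^x$ survives. Thus
\begin{equation}\label{eqSeed}
\P(\xi^Q\text{ dies out})\to0\qquad\text{as }r\to\infty.
\end{equation}
Lemma \ref{LemSite}, at level $\beta(I^-)\vee\beta(I^+)$, gives for every site $x\in I$
$$\beta(I)\leq\beta(I^-)\vee\beta(I^+)+C-2\log\rho_x.$$
Consequently there is $C_1$, depending only on $k$ and $\eta$, such that for every integer $\ell\geq1$, with $\eta$-probability at least $7/8$,
\begin{equation}\label{eqMax}
\beta[0,2k\ell]\leq C_1+\max_{0\leq i<2k}\beta[i\ell,(i+1)\ell].
\end{equation}
Fix $r$ such that the probability in \eqref{eqSeed} is less than $\e(K+C_1)/(512k^2)$.

Let $n\geq2r$, and suppose that the implication fails for some $t$. It still fails if $t$ is replaced by $t\vee\inf_\omega\beta[0,kn]$. So for large $n$ we may assume $t-C_1\geq t_0(K+C_1,r)$. By \eqref{eqMax} with $\ell=n-r$ and stationarity, each of the events
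$$\{\beta[r,n]\geq t-C_1\},\qquad\{\beta[-n,-r]\geq t-C_1\}$$
has probability at least $1/(16k)$. The event $\{\alpha[-n,n]\leq t+K\}$ has probability at least $1/2$. All three are preserved by lowering infection rates and raising recovery rates. By \eqref{iid} and Harris' inequality for $\eta$,
$$\eta\big[\mathcal B(r,n,t-C_1,K+C_1)\big]\geq1/(512k^2).$$
With Lemma \ref{LemBad}, this contradicts the choice of $r$.
\end{proof}

\subsection{Growth of the lifetimes}
Assume $\rho(\eta)>0$. By Lemma \ref{LemMerge} we can fix $K>0$ with the following property. If $x\geq K$, and an interval with $\beta\leq t$ contains two disjoint intervals with $\alpha\geq t+x$, then it satisfies $\alpha\geq t+1.99x$. Fix $R=2^p$ so large that $1.99^{p-2}-1\geq R^{0.99}$. Let $a_j$ be the smallest median of $\alpha[0,R^j)$; this sequence is nondecreasing.

Let $j$ be large, $n:=R^{j-1}/4$ and $t:=a_{j-1}-K$. Then $\eta(\alpha[-n,n]\leq t+K)\geq1/2$. Lemma \ref{LemRare}, with $k=4R^2$, shows that $\beta[0,R^{j+1})<t$ with probability at least $3/4$. Split $[0,R^{j+1})$ into $R$ blocks of length $R^j$. By independence, with probability at least $7/8$, at least $R/4=2^{p-2}$ of them satisfy $\alpha\geq a_j$.

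When both events occur, we merge these blocks in consecutive pairs, $p-2$ times. Since $a_j-t\geq K$, we get $\alpha[0,R^{j+1})\geq t+1.99^{p-2}(a_j-t)$. This has probability at least $5/8$, so $a_{j+1}$ satisfies the same bound. Therefore, for all large $j$,
$$a_{j+1}-a_j\geq R^{0.99}\,(a_j-a_{j-1}+K).$$
It follows that $a_j\geq c\,(R^j)^{0.99}$ for large $j$. If $m\leq0$, then \eqref{eqLLN} gives $a_j\leq C(R^j)^{0.91}$, which is incompatible with this. Hence $m>0$, and Theorem \ref{ThMain} is proved.\hfill$\Box$

\section{Proof of Theorem \ref{ThDich}}\label{SectDich}

\subsection{Sketch of the proof}
Let $\eta$ be critical, so that $m=0$ by Theorem \ref{ThMain}. The errors in Lemma \ref{LemX} are smaller, by a power of $n$, than the quantities they approximate. So if these quantities grow like a power of $n$, the potential behaves like a nondegenerate centered random walk. We then couple it with a Brownian motion, and use the bad and good environments of \cite{Dev}.

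\subsection{The two regimes}
Let $\psi$ be the infimum of those $\gamma\in(0,1]$ for which $(H_\gamma)$ holds. If $\psi=0$, then (a) holds by \eqref{eqTight}. From now on we assume $\psi>0$, and prove (b).

Fix $\gamma$ such that $(H_\gamma)$ holds, $\theta<\psi$ and $\theta\neq1/2$. By \eqref{eqXrise}, \eqref{eqXmean} and the union bound, $\psi\leq\theta\vee\frac12$. Thus $\theta<\psi\leq1/2$. Put
$$\vartheta:=\tfrac12-\theta,\qquad\sigma_\ell:=\|\overline X[0,\ell)\|_2/\sqrt\ell.$$
By \eqref{eqXblocks}, $|\sigma_{k\ell}-\sigma_\ell|\leq C\ell^{-\vartheta}$. So $\sigma_\ell$ has a limit $\sigma$, and $|\sigma_\ell-\sigma|\leq C\ell^{-\vartheta}$.

\begin{lemma}
We have $\sigma>0$.
\end{lemma}

\begin{proof}
Otherwise $\|X(I)\|_2\leq C|I|^\theta$ for every block $I$. Let $\kappa:=(\psi-\theta)/2$ and $\ell:=\lceil n^{1-\kappa}\rceil$. At most $Cn^{2\kappa}$ sub-blocks of $[0,n)$ have their endpoints in $\ell\Z$, so the maximum of $|X|$ over them has $L^2$ norm at most $Cn^{\theta+\kappa}$. By \eqref{eqXrise}, the definition of $\psi$ and the union bound, the maximum of $|X|$ over sub-blocks of length at most $\ell$ has $L^2$ norm at most $n^{(1-\kappa)\psi+o(1)}$. Every sub-block is a union of at most three blocks of these kinds. By \eqref{eqXadd} and \eqref{eqXrise}, there is $\psi'<\psi$ such that $\|f[0,n)\|_2\leq Cn^{\psi'}$ for $f\in\{\alpha,\beta\}$.

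We extend this to all moments. Given $x>0$, let $n_0:=0$, and let $n_{i+1}$ be the least integer such that $f[n_i,n_{i+1})>x$. The increments $n_{i+1}-n_i$ are i.i.d. By \eqref{eqSub}, $f[0,n)\leq j(x+C)$ on $\{n_j>n\}$. Hence
$$\eta\big(f[0,n)>j(x+C)\big)\leq\eta\big(f[0,n)>x\big)^j,\qquad j\geq1.$$
Taking $x=C'n^{\psi'}$ with $C'$ large gives $(H_{\psi'})$, which contradicts the definition of $\psi$.
\end{proof}

\subsection{Coupling with a Brownian motion}
Fix $\e\in(0,1/10)$, and let $\ell:=\lceil n^\e\rceil$.

\begin{lemma}\label{LemCoupling}
For large $n$, the environment can be coupled with a two-sided Brownian motion $W$ so that, with probability at least $1-1/n$, every real interval $J\subset[-n,n]$, of length $|J|$, satisfies
\begin{equation}\label{eqCoupling}
|\alpha(J)-\sigma_\ell W^\uparrow(J)|+|\beta(J)-\sigma_\ell W^\downarrow(J)|\leq n^{-\e\vartheta/2}\sqrt{|J|}+n^\e.
\end{equation}
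\end{lemma}

\begin{proof}
We use the theorem of Sakhanenko \cite{Sakh} (see also \cite{Shao}). For $q>2$, independent centered variables $Y_1,\dots,Y_N$ can be coupled with independent centered Gaussian variables $G_i$, with the same variances, so that
$$\E\max_{k\leq N}\Big|\sum_{i\leq k}(Y_i-G_i)\Big|^q\leq C_q\sum_{i\leq N}\E|Y_i|^q.$$
We apply it on each side of the origin to $Y_i:=\overline X[i\ell,(i+1)\ell)$, for which $\|Y_i\|_q\leq C_q\sqrt\ell$. We realize the $G_i$ as the corresponding increments of $\sigma_\ell W$. Together with \eqref{eqXadd}, \eqref{eqXblocks} and \eqref{eqXmean}, this gives for every block $[y,z)\subset[-2n,2n]$
$$\big\|X[y,z)-\sigma_\ell(W(z)-W(y))\big\|_q\leq C_qn^{1/q}\big(\ell^{-\vartheta}\sqrt{z-y}+\sqrt\ell\big).$$
Here we used $(z-y)^\theta\leq\ell^{-\vartheta}\sqrt{z-y}+\sqrt\ell$. The errors in \eqref{eqXrise} satisfy the same bound.

Choose $q$ large. By Markov's inequality, with probability at least $1-1/n$ all these errors are at most $n^{\e\vartheta/4}(\ell^{-\vartheta}\sqrt{z-y}+\sqrt\ell)$, and $W$ oscillates by at most $\log n$ on each unit interval of $[-2n,2n]$. We take the maximum and the minimum over sub-blocks. By \eqref{eqSub}, rounding the endpoints of $J$ changes $\alpha$ and $\beta$ by at most $C$. This proves \eqref{eqCoupling}.
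\end{proof}

By L\'evy's theorem, $W^\uparrow[0,1]$ has the law of $\sup_{[0,1]}|W|$. So \eqref{eqCoupling} and \eqref{eqTight} prove the convergence in law in (b).

We call $W$ {\it regular} if
\begin{itemize}
\item for every level $x\in[1,n]$, $[x_{-1},x_2]\subset[-x^2\log^2n,\,x^2\log^2n]$;
\item $|W(s)-W(s')|\leq\sqrt{|s-s'|\vee1}\,\log n$ for all $s,s'\in[-n,n]$.
\end{itemize}
This has probability at least $1-1/n$ for large $n$. The second condition follows from Gaussian tails. For the first one, let $y$ be the power of $2$ in $[x,2x)$. On disjoint intervals of length $y^2$, independently and with a fixed positive probability, $W$ falls by $y$ and then rises by $y$. This creates an $x$-extremum. So the first condition fails with probability at most $e^{-c\log^2n}$.

Set $h:=\lceil n^{2\e}\rceil$ and $H:=\lfloor\sqrt n/\log^3n\rfloor$. For $x\in[h,H]$ and $|J|\leq2x^2\log^2n$, the right-hand side of \eqref{eqCoupling} is $o(x/\log^2n)$, uniformly in $x$.

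\subsection{The upper bound}
Take $a$ from Fact \ref{FactSign}(ii). By scaling, outside an event of probability at most $n^{-\delta/2+2\e}$, $W$ is regular, \eqref{eqCoupling} holds, and some $x\in[h,H]$ is an $a$-strong change of sign with ascending central slope. Let $H_-,H_+\geq(1+a)x$ be the heights of the two neighbouring slopes. Then
\begin{gather*}
W^\uparrow[x_{-1},x_2]=x,\qquad W^\downarrow[x_{-1},0]=H_-,\qquad W^\downarrow[0,x_2]=H_+,\\
W^\downarrow[x_{-1},x_2]\geq H_-+H_+-x\geq H_-\vee H_++ax.
\end{gather*}
Let $y:=\lceil x_{-1}\rceil$, $z:=\lfloor x_2\rfloor$ and $s:=\max(\alpha[y,z],\beta[y,0],\beta[0,z])$. For large $n$, we get $y<0<z$, $s\leq\sqrt n/2$ and $\beta[y,z]\geq s+\sigma ax/2$.

Let $T:=ne^s\leq e^{\sqrt n}$, and let $p$ be the quenched probability that $\xi^0$ reaches $z$ by time $T$. We apply the strong Markov property when the first crossing from $y$ to $0$ is completed, and then \eqref{eqEarly}:
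$$p/2\leq\po[\HH([y,z],2T)]\leq4ne^{-\sigma ax/2}.$$
The same bound holds for reaching $y$. By \eqref{eqLate}, $\po[\VV([y,z],T)]\leq2^{-n}$. Thus $\po(\xi^0_T\neq\emptyset)\leq1/n$ in these environments, and
$$\P(\xi^0_t\neq\emptyset)\leq2n^{-\delta/2+2\e},\qquad t\geq e^{\sqrt n}.$$
Taking $n=\lfloor\log^2t\rfloor$, and then $\e$ small, gives the upper bound in (b).

\subsection{The lower bound}
We create the margin required by Lemma \ref{LemGood} by tilting the potential. Let
$$\varphi(s):=\mathrm{sgn}(s)\big(\sqrt{1+|s|\wedge n}-1\big)/\log n,\qquad\widetilde W:=W-\varphi.$$
Let $\mathcal G$ be the event that $\widetilde W$ is regular and that its central $x$-slope, whose support we call $J(x)$, is ascending for all $x\in[h,H]$. By Fact \ref{FactSign}(i), the same event for $W$ has probability at least $n^{-\delta/2}$. Since $\int(\varphi')^2$ is bounded, the Cameron--Martin formula and H\"older's inequality show that $\mathcal G$ has probability at least $n^{-\delta/2-\e}$ for large $n$.

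On $\mathcal G$, the interval $J(x)$ contains $0$ and has length at least $x^2/\log^2n$. So $\varphi$ increases by at least $x/(2\log^2n)$ on it. As $\varphi$ is nondecreasing,
$$W^\uparrow(J(x))\geq x+x/(2\log^2n),\qquad W^\downarrow(J(x))\leq x.$$
If \eqref{eqCoupling} also holds, then $\alpha(J(x))-\beta(J(x+1))\geq n^\e$ for all integers $x\in[h,H)$, and $\alpha(J(H))\geq\sigma H/2$. Lemma \ref{LemGood} applies to $J(h)\subset J(h+1)\subset\dots\subset J(H)$, and $J(h)\subset[-n^{5\e},n^{5\e}]$. By additivity and translation invariance,
$$\P(\xi^0_t\neq\emptyset)\geq n^{-\delta/2-7\e},\qquad t\leq e^{\sigma H/2}.$$
Taking $n=\lceil(\log t)^{2+\e}\rceil$, and then $\e$ small, ends the proof of Theorem \ref{ThDich}.\hfill$\Box$

\section{Proofs of Lemma \ref{LemEdge} and Proposition \ref{PropPot}}\label{SectTech}

\subsection{Proof of Lemma \ref{LemEdge}}
All paths below stay in $I$. Let $\{y,y+1\}$ be the edge; we may assume that both its ends belong to $I$. Put $B:=e^t$, $T_1:=B\vee e^{\alpha(I^-)}$ and $T_2:=B\vee e^{\alpha(I^+)}$. By reversal the hypothesis is symmetric in $I^-$ and $I^+$, so we may assume $T_2\leq T_1$. Let $T:=3T_2$.

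We use the following consequence of planarity, and its mirror image. Let $\zeta^-$ be the process restricted to $I^-$ and fully infected at time $0$. Let $S$ be a time at which $y$ recovers in $\zeta^-$. Then
\begin{equation}\label{eqPlanar}
\text{a path defined on $[0,S]$ which ends in $I^-$ ends in $\zeta^-_S$.}
\end{equation}
This is clear if the path stays in $I^-$. Otherwise it enters $I^-$ for the last time at $y$. It then has to meet the path of $\zeta^-$ which is at $y$ just before time $S$.

Let $D$ be the event that no path starts in $(I^+\times\{-T\})\cup(\{y+1\}\times[-T,0])$, stays in $I^+$ up to time $0$, and lasts until time $T$. This event is decreasing, and does not depend on the Poisson processes of $I^-$ at negative times.

\medskip\noindent{\bf First step.} We show that
\begin{equation}\label{eqStep1}
\po[\VV(I,T_1+2T)^c]\geq\po(D)/2.
\end{equation}
Let $S_1<S_2<\dots$ be the recovery times of $y$ in $\zeta^-$. Let $A_k$ be the event that $S_k$ is the last of them and that $\zeta^-_{T_1}=\emptyset$. These events are disjoint, and their union has probability at least $1/2$. Let $D_k$ be the event $D$ shifted in time by $S_k$.

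Condition on the Poisson processes of $I^-$ up to the stopping time $S_k$. The remaining ones, seen from time $S_k$, are still independent Poisson processes, and $A_k$ and $D_k$ are decreasing in them. Hence $\po(A_k\cap D_k)\geq\po(A_k)\po(D)$.

On $A_k\cap D_k$, no path lasts from time $-T$ to time $T_1+T$. Indeed, by $D_k$ such a path is in $I^-$ at time $S_k$, hence in $\zeta^-_{S_k}$ by \eqref{eqPlanar}. By $A_k$ it never visits $y$ afterwards. So it remains in $\zeta^-$, which is empty at time $T_1$. Summing over $k$ gives \eqref{eqStep1}.

\medskip\noindent{\bf Second step.} By reversal, $\po(D)=\po(D')$, where $D'$ is the event that no path starts at time $-T$, stays in $I^+$ from time $0$ on, and ends in $(\{y+1\}\times[0,T])\cup(I^+\times\{T\})$.

For $v\in[0,T]$, let $\zeta^+$ be the process restricted to $I^+$ and fully infected at time $-v$. Let $S$ be the last recovery time of $y+1$ in $\zeta^+$. Suppose that $\zeta^+_{T_2-v}=\emptyset$, that $S\in[-2B,-B]$, and that no path joins $I^-\times\{S\}$ to $I^+\times\{0\}$. A path from time $-T$ which is in $I^+$ at time $0$ is then in $I^+$ at time $S$, hence in $\zeta^+_S$. So it never returns to $y+1$, and it dies before time $T$. Thus $D'$ occurs.

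We decompose according to the index of the last recovery and use Harris' inequality, as in the first step. The hypothesis of the lemma gives
$$\po(D')\geq\tfrac18\,\po\big(\zeta^+_{T_2-v}=\emptyset,\ S\in[-2B,-B]\big).$$
The joint law of $\zeta^+_{T_2-v}$ and $S+v$ does not depend on $v$, and $T\geq T_2+2B$. Integrating over $v\in[0,T]$ therefore gives $T\po(D')\geq B/16$. With \eqref{eqStep1}, we get $\po[\VV(I,7T_1)^c]\geq B/(96T_2)$. Finally \eqref{eqEarly} yields $e^{\alpha(I)}\leq CT_1T_2/B$, which is the claim.\hfill$\Box$

\subsection{Proof of Proposition \ref{PropPot}}
All intervals below are contained in $I$, all levels are at least $h$, and $(f,g)$ is either $(\alpha,\beta)$ or $(\beta,\alpha)$. We may assume that $M$ is an integer.

In an optimal family for $f_t(J)$ we may keep only the members with $f>t$, and there are at most $M$ of them. This gives the following properties.
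\begin{itemize}
\item On $[h,\infty)$, $t\mapsto f_t(J)$ is convex and piecewise affine, with integer slopes in $[-M,0]$. So it has at most $M$ kinks.
\item If $f(J)>t\geq s$, then $f_s(J)\geq f_t(J)+t-s$.
\item If the $J_i\subset J$ are disjoint, then $\sum_if_t(J_i)\leq f_t(J)$. If in addition $f(J_i)\leq t+u$ for all $i$, where $u\geq0$, this sum is at most $Mu$.
\end{itemize}

We also need a {\it thinning} remark. Suppose that every component of $J\setminus Z$ satisfies $f\leq r$. Then some subset of $Z$ with at most $2M$ cells has the same property. Indeed, take a minimal such subset. Each of its cells, together with the two adjacent components, forms an interval with $f>r\geq h$. Keeping every other one of these intervals gives a disjoint family.

\medskip\noindent{\bf First step: cuts.}
Let $w:=C\log n$ with $C$ large, and $u:=5Mw$. For disjoint $J_1,J_2\subset J$,
\begin{equation}\label{eqA1}
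f(J_1)+f(J_2)\leq f(J)+g(J)+u.
\end{equation}
This follows from monotonicity if $f(J_1)+f(J_2)<2g(J)$, and otherwise from Lemma \ref{LemMerge} with $t=g(J)$ and \eqref{eqSub}.

Call a cell a {\it $t$-cut for $f$} if every interval $J$ containing it satisfies
$$(f(J)-t)_+\leq(f(J^-)-t)_++(f(J^+)-t)_++w.$$
In that case $f_t(J)\leq f_t(J^-)+f_t(J^+)+w$. We claim that
\begin{equation}\label{eqA2}
\text{if $g(J)>t+u$, then $J$ contains a $t$-cut for $f$.}
\end{equation}
Let $Z$ be the set of sites $x\in I$ with $\rho_x(e^t)\geq1/(2n^2)$. By Lemma \ref{LemSite}, they are $t$-cuts for $\beta$. If $\alpha(J)>t$, then $J$ meets $Z$. This proves \eqref{eqA2} for $f=\beta$.

Now suppose that $J$ contains no $t$-cut for $\alpha$. Then the hypothesis of Lemma \ref{LemEdge} fails in $I$ for every edge $d\in J$. So there are sites $x<d<z$ of $I$ and $s\in[e^t,2e^t]$ with $\po[(x,0)\to(z,s)]\geq1/(2n^2)$. We have $x\in Z$, and $z\in Z$ by reversal. Also $\beta[x,z]\leq t+w$ by \eqref{eqEarly}. Thus every component of $J\setminus Z$ satisfies $\beta\leq t+w$. We thin $Z$ and cut at the remaining sites. This gives $\beta(J)\leq t+(4M+1)w\leq t+u$, and proves \eqref{eqA2} for $f=\alpha$.

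\medskip\noindent{\bf Second step: pure families.}
We show that every interval $J$ contains, for every level $t$, disjoint intervals $G_j$ such that
\begin{equation}\label{eqPure}
g(G_j)\leq t+u<f(G_j),\qquad\sum_j(f(G_j)-t)\geq f_t(J)-5Mu.
\end{equation}
We call them a {\it pure family for $f_t(J)$}.

By \eqref{eqA2} and thinning, we can remove from $J$ at most $2M$ $t$-cuts for $f$, so that every remaining component $P$ satisfies $g(P)\leq t+u$. Then $f_t(J)\leq\sum_Pf_t(P)+2Mu$. The optimal families of the components have at most $M$ members in total. By \eqref{eqA1}, replacing two consecutive members in a component by their convex hull costs at most $2u$. So $\sum_Pf_t(P)\leq\sum_P(f(P)-t)_++2Mu$. Discarding the components with $f(P)\leq t+u$ costs at most $Mu$, and we obtain \eqref{eqPure}.

\medskip\noindent{\bf Third step: between two kinks.}
Let $\Phi_t:=g_t-f_t$, $R_t:=\max_{J\subset I}\Phi_t(J)\geq0$ and $\Delta:=12Mu$. Let $h+\Delta\leq s\leq t$, and suppose that $r\mapsto f_r(I)$ is affine on $[s-\Delta,t+\Delta]$, with slope $-k$. We prove that
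\begin{align}
\Phi_s(I)&\geq\Phi_t(I)-(t-s)-Mu,\label{eqKa}\\
R_s&\geq R_t+(t-s)-19Mu\qquad\text{if }R_t>7Mu.\label{eqKb}
\end{align}

Take a pure family $G_1<G_2<\dots$ for $f_s(I)$. On $[s-\Delta,t+\Delta]$, the function $r\mapsto f_r(I)-\sum_j(f(G_j)-r)$ is affine and nonnegative. Its slope is an integer, and its value at $s$ is at most $5Mu$. So it is constant, and the family has $k$ members.

At level $t+\Delta$, we compare this family with those obtained by deleting $G_j$, or by replacing $G_j,G_{j+1}$ by their hull $U_j$. This gives
$$f(G_j)\geq t+7Mu,\qquad f(G_j)+f(G_{j+1})-f(U_j)\geq t+7Mu.$$
By \eqref{eqA2}, $G_j$ contains a $t$-cut $z_j$ for $g$. By \eqref{eqA1}, $g(U_j)\geq t+6Mu$. Removing $z_1,\dots,z_k$ from $I$ leaves intervals $K_0<\dots<K_k$, some possibly empty. Cutting $U_j$ at $z_j$ and $z_{j+1}$ leaves $K_j$ and two pieces on which $g\leq s+u\leq t+u$. Therefore
\begin{equation}\label{eqInner}
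g(K_j)>t,\qquad0<j<k.
\end{equation}
It follows that
$$g_s(I)\geq\sum_jg_t(K_j)+(k-1)(t-s)\geq g_t(I)-Mu+(k-1)(t-s).$$
Since $f_s(I)=f_t(I)+k(t-s)$, this proves \eqref{eqKa}.

For \eqref{eqKb}, let $J$ satisfy $\Phi_t(J)=R_t>7Mu$. We have $g_t(J)\leq\sum_lg_t(J\cap K_l)+Mu$. So $g(J\cap K_l)>t+u$ for some $l$. Let $i\leq j$ be the first and the last such index. Then
$$g_t(J)\leq\sum_{l=i}^jg_t(K_l)+2Mu.$$
If $i<j$, then $J\cap K_i\not\subset G_{i+1}$ and $J\cap K_j\not\subset G_j$ by \eqref{eqPure}. Thus $J$ contains $G_{i+1},\dots,G_j$, and in all cases $f_t(J)\geq\sum_{i<l\leq j}(f(G_l)-t)$. Let $K$ be the hull of $K_i$ and $K_j$, and let $\Sigma:=\sum_{i<l\leq j}(f(G_l)-s)\geq0$. By \eqref{eqInner} and the choice of $i$ and $j$, $g(K_l)>t$ for all $l\in[i,j]$. Consequently
\begin{equation}\label{eqK}
g_s(K)-\Sigma\geq R_t+(t-s)-2Mu>5Mu.
\end{equation}

A pure family for $g_s(K)$ is therefore nonempty. Let $L$ and $L'$ be its first and last members, and $J'$ their hull. Then $g_s(J')\geq g_s(K)-5Mu$. It remains to bound $f_s(J')$.

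By \eqref{eqA2}, there are $s$-cuts $y\in L$ and $y'\in L'$ for $f$; we take $y=y'$ if $L=L'$. Let $J''$ be the set of cells strictly between them. As $f\leq s+u$ on $L$ and $L'$, we have $f_s(J')\leq f_s(J'')+3Mu$.

If $i\geq1$, the interval $G_i$ begins to the left of $K$. It does not contain $L$, because $g(G_i)\leq s+u<g(L)$. So its part to the right of $y$, if any, lies in $L$. Keeping only its part strictly to the left of $y$ thus lowers $(f(G_i)-s)_+$ by at most $2u$. If $j<k$, we treat $G_{j+1}$ and $y'$ symmetrically. After this trimming, the $G_l$ with $l\leq i$ or $l>j$ are disjoint from $J''$. Hence
$$f_s(J'')+\sum_{l\leq i\text{ or }l>j}(f(G_l)-s)-4u\leq f_s(I)\leq\sum_l(f(G_l)-s)+5Mu.$$
This gives $f_s(J')\leq\Sigma+12Mu$. So $\Phi_s(J')\geq g_s(K)-\Sigma-17Mu$, and \eqref{eqKb} follows from \eqref{eqK}.

\medskip\noindent{\bf Fourth step: conclusion.}
Consider the levels at distance at least $\Delta$ from $h$ and from all kinks of $r\mapsto f_r(I)$. They form at most $M+1$ closed intervals, to which the third step applies. The other levels have total length at most $(2M+1)\Delta$. Both $\Phi_r(I)$ and $R_r$ are $M$-Lipschitz in $r$. Summing \eqref{eqKa} therefore gives
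$$\Phi_h(I)\geq\Phi_t(I)-(t-h)-CM^3u,\qquad t\geq h.$$
Since $f$ and $g$ can be exchanged and $M^3u=5M^4w$, this proves \eqref{eqLevel}.

We apply \eqref{eqLevel} to $J\subset I$ with $t=h\vee g(I)$, for which $\Phi_t(J)\leq0$. This gives $R_h\leq(g(I)-h)_++CM^3u$.

For the reverse inequality, we may assume that $t:=g(I)-14M^2u$ is at least $h$. Let $r\in[h,t]$. A pure family for $g_r(I)$ has at most $M$ members, and its sum in \eqref{eqPure} is at least $9M^2u$. So one member $L$ has $g_r(L)\geq9Mu$, while $f_r(L)\leq Mu$. Thus $R_r>7Mu$ on $[h,t]$, and we can sum \eqref{eqKb} as above. We obtain
$$R_h\geq t-h-CM^3u\geq g(I)-h-C'M^3u.$$
The two choices of $(f,g)$ give the two parts of \eqref{eqRise}.\hfill$\Box$

\end{document}
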